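\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFh}{\widehat{\HF}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Spinc}{\mathrm{Spin}^c}

\title{Concordance of tight fibered knots and fractional Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using Zemke's trace formula and, in one step, Cohen's description of cobordism
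maps as compositions, we show that a smooth concordance between tight fibered knots
preserves the Heegaard Floer contact class in every cyclic branched cover of
degree a power of two. It follows that concordant tight fibered knots have the
same fractional Dehn twist coefficient and the same number of prime summands,
and that prime tight fibered knots with distinct coefficients are linearly
independent in the concordance group. As an application, we prove Baker's
conjecture for the knots of the simple singularities: each of $T_{2,2g+1}$,
$T_{3,4}$ and $T_{3,5}$ is the only tight fibered knot in its concordance class.
\end{abstract}

\maketitle

\section{Introduction}

A fibered knot $K\subset S^3$ is called \emph{tight} if its open book supports
the tight contact structure. By a theorem of Hedden \cite{Hedden}, this happens
exactly when $K$ is strongly quasipositive, and exactly when $\tau(K)=g(K)$.
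Algebraic knots, positive braid knots and L-space knots are examples. In 1976,
Rudolph \cite{Rudolph} asked whether algebraic knots are linearly independent in
the smooth concordance group. Baker \cite{Baker} conjectured much more, namely
that concordant tight fibered knots are isotopic, and showed that this would
follow from the slice-ribbon conjecture. His conjecture is equivalent to the
linear independence of all prime tight fibered knots. The unconditional results
in this direction that we know of concern knots whose invariants can be computed
explicitly. Litherland \cite{Litherland} proved that positive torus knots are
independent. Hedden--Kirk--Livingston \cite{HKL} and Conway--Kim--Politarczyk
\cite{CKP} used Casson--Gordon invariants to treat families of iterated torus
knots. Livingston \cite{Livingston} showed that a nontrivial connected sum of
positive torus knots is not concordant to an L-space knot. On the other hand,
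Misev \cite{Misev} constructed, for each $g\geq2$, infinitely many tight fibered
knots with the Seifert form of $T_{2,2g+1}$, so the Seifert form cannot decide
the conjecture even for these torus knots.

\subsection{Results}
We show that concordance preserves part of the Nielsen--Thurston data of the
monodromy of an arbitrary tight fibered knot. Write $\omega(K)$ for the
fractional Dehn twist coefficient of the monodromy of $K$. If $K$ is nontrivial,
with prime decomposition $J_1\#\cdots\#J_r$, set
\[
r(K)=r\qquad\text{and}\qquad\mu(K)=\min_i\omega(J_i).
\]

\begin{theorem}\label{MainTheorem}
Let $K$ and $K'$ be nontrivial tight fibered knots which are smoothly
concordant. Then $r(K)=r(K')$, $\mu(K)=\mu(K')$, and $\omega(K)=\omega(K')$.
\end{theorem}

\begin{corollary}\label{Independence}
Any family of prime tight fibered knots with pairwise distinct fractional Dehn
twist coefficients is linearly independent in the smooth concordance group.
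\end{corollary}

\begin{corollary}\label{Simple}
A tight fibered knot which is smoothly concordant to one of the positive torus
knots $T_{2,2g+1}$, $T_{3,4}$, $T_{3,5}$ is isotopic to it.
\end{corollary}

In particular, Misev's examples are not concordant to $T_{2,2g+1}$. Since
L-space knots are prime \cite{Krcatovich}, Theorem \ref{MainTheorem} also extends
Livingston's theorem to connected sums of arbitrary L-space knots.

\begin{remark}
We do not prove Baker's conjecture in general, and we do not answer Rudolph's
question. Theorem \ref{MainTheorem} says nothing about two prime knots with the
same coefficient. Corollary \ref{Simple} concerns the cases in which the genus
and the coefficient are easily seen to determine the knot.
\end{remark}

Theorem \ref{MainTheorem} rests on the following statement. Let $Y_n(K)$ be the
$n$-fold cyclic branched cover of a fibered knot $K$, and let
$c_n(K)\in\HFh(-Y_n(K))$ be the contact class of the lifted open book. The
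mirror image of a concordance $A$ from $K$ to $K'$ has an $n$-fold branched
cover $Z_n(A)$, which is a cobordism from $-Y_n(K)$ to $-Y_n(K')$.

\begin{theorem}\label{ContactTheorem}
If $A$ is a smooth concordance between nontrivial tight fibered knots $K$ and
$K'$, and $n$ is a power of $2$, then $\Fh_{Z_n(A)}(c_n(K))=c_n(K')$.
\end{theorem}

No symplectic hypothesis is made on $A$. One step of the proof uses the principle of
Cohen's paper \cite{Cohen}, that gluing $4$-manifolds is composition of
morphisms. The exterior of the lifted concordance defines a morphism of bordered
invariants which acts on all fillings at once. This lets us replace $Y_n(K)$ by
a closed surface bundle, where the question becomes the value of a single element
of $\F_2$. Cutting along a Seifert hypersurface expresses this element through
the trace of an $n$-fold composite $\alpha^n$, and $\tr(\alpha^2)=\tr(\alpha)$
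over $\F_2$. To deduce Theorem \ref{MainTheorem}, we measure how far the contact
class travels in a surgery mapping cone before it dies. For a prime knot this
distance is $n\omega(K)$, up to a bounded error.

Several ingredients have precedents. Guth--Hayden--Kang--Park \cite{GHKP} studied
bordered morphisms induced by concordances. Our trace computation is in the
spirit of the congruences for Seiberg--Witten invariants of covers in
\cite{RuanWang}, and contact classes of branched double covers have been studied
equivariantly in \cite{Kang,IT}. Following the contact class through a mapping
cone goes back to Hedden--Plamenevskaya \cite{HP} and Mark--Tosun \cite{MT}, and
the use of a lexicographic order is modeled on \cite{Hom,DHST}. For other
relations between $\omega$ and Floer homology, see \cite{HM,BNS,BH}.

\section{Background}

All knots are oriented, all concordances are smooth, and all Floer groups have
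coefficients in $\F=\F_2$. A cobordism map is summed over all $\Spinc$
structures unless one is specified.

\subsection{Open books}
Let $F$ be a compact oriented surface of genus $g\geq1$ with connected boundary.
Write $t_a$ for the right-handed Dehn twist about a curve $a$, and $t_\partial$
for the one about a boundary-parallel curve. A mapping class $\varphi$ of $F$
rel boundary determines a contact manifold $Y(\varphi)$, a contact class
$c(\varphi)\in\HFh(-Y(\varphi))$, and a coefficient $\omega(\varphi)\in\mathbb Q$.
Let $F_0\subset F$ be the piece of the Nielsen--Thurston decomposition which
contains $\partial F$. We use the following facts.
\begin{enumerate}
\item[(F1)] We have $\omega(\varphi^nt_\partial^m)=n\omega(\varphi)+m$ and
$|\omega(\varphi\psi)-\omega(\varphi)-\omega(\psi)|\leq1$. If $\varphi$ fixes an
essential arc, then $\omega(\varphi)=0$ \cite{IK}.
\item[(F2)] If $Y(\varphi)$ is tight, then $\omega(\varphi)\geq0$, with strict
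inequality when $\varphi$ is pseudo-Anosov on $F_0$ \cite{HKM1,KR}.
\item[(F3)] If $\varphi$ is pseudo-Anosov and $\omega(\varphi)\geq1$, then
$Y(\varphi)$ is weakly fillable \cite{HKM2}.
\end{enumerate}

\begin{lemma}\label{Thresholds}
Suppose that $Y(\varphi)$ is a rational homology sphere. If $\omega(\varphi)<0$,
then $c(\varphi)=0$. If $\omega(\varphi)\geq3$, then $c(\varphi)\neq0$.
\end{lemma}

\begin{proof}
In the first case $Y(\varphi)$ is overtwisted by (F2), so its contact class
vanishes \cite{OScontact}.

In the second case, let $\varphi'=\varphi$ if $\varphi$ acts nontrivially on
isotopy classes of curves. Otherwise let $\varphi'=t_b^{-1}\varphi$ for some
nonseparating curve $b$. Attracting laminations of pseudo-Anosov maps are dense
in the space of projective measured laminations, so one of them, $\Lambda$, is
moved by $\varphi'$. If $a$ is a nonseparating curve close enough to $\Lambda$,
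then $a$ and $\varphi'(a)$ fill $F$. Hence $\psi=t_a^{-k}\varphi'$ is
pseudo-Anosov for large $k$ \cite{Fathi}. By (F1), $\omega(\psi)\geq1$, so
$Y(\psi)$ is weakly fillable by (F3). Since $Y(\varphi)$ is obtained from
$Y(\psi)$ by Legendrian surgeries, it is weakly fillable as well \cite{EH}. It is
a rational homology sphere, so it is strongly fillable \cite{OhtaOno}, and
therefore $c(\varphi)\neq0$ over $\F$ \cite{Ghiggini}.
\end{proof}

\begin{lemma}\label{Types}
Let $K\subset S^3$ be a tight fibered knot of genus $g\geq1$. If $K$ is
composite, then $\omega(K)=0$. If $K$ is prime, then either
$\omega(K)\geq1/(4g-2)$, or $K$ is the $(p,q)$-cable of a possibly trivial knot,
with $p\geq2$, $q\geq1$ and $\omega(K)=1/pq$. In particular, $\omega(K)>0$ when
$K$ is prime.
\end{lemma}

\begin{proof}
The monodromy of a composite knot fixes an essential arc, so (F1) gives the first
claim. Let $K$ be prime. If the monodromy is pseudo-Anosov on $F_0$, with $k$
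prongs along $\partial F$, then $\omega(K)\in\frac1k\Z$, and $\omega(K)>0$ by
(F2). The Euler--Poincar\'e formula gives $k\leq-2\chi(F_0)\leq4g-2$. If the
monodromy is periodic on $F_0$, then the outermost JSJ piece of the knot exterior
is Seifert fibered. As $K$ is prime, this piece is a torus knot exterior or a
cable space. Then $\omega(K)=1/pq$ by \cite[Section 4]{KR}, and $q>0$ by (F2).
\end{proof}

\subsection{Floer homology}
For a closed oriented surface $\Sigma\subset Y$ of genus $G\geq2$, let
$\HF^\circ(Y|\Sigma)$ be the sum of the groups $\HF^\circ(Y,\mathfrak s)$ with
$\langle c_1(\mathfrak s),[\Sigma]\rangle=2G-2$. These $\Spinc$ structures are
not torsion, so $\HF^+(Y|\Sigma)$ is finite-dimensional. We need the following
results of Ozsv\'ath and Szab\'o \cite{OScontact,OSsymp}.
\begin{enumerate}
\item[(O1)] If $M$ fibers over $S^1$ with fiber $\Sigma$, then
$\HF^+(M|\Sigma)\cong\F$. The group $\HFh(M|\Sigma)$ has one generator in each
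$\Z/2$-grading. We write $\widehat c$ for the one with nonzero image in $\HF^+$.
\item[(O2)] Let $\varphi$ be an open book with pages of genus at least $2$, and
let $M$ be page-framed surgery on the binding in $-Y(\varphi)$. With the
appropriate orientation convention for the fiber, the two-handle cobordism from
$M$ to $-Y(\varphi)$ sends $\widehat c$ to $c(\varphi)$
\cite[Proposition 3.1]{OScontact}.
\item[(O3)] If $a$ is an essential curve on the page which is not
boundary-parallel, then the two-handle cobordism from $-Y(\varphi)$ to
$-Y(\varphi t_a^{-1})$ sends $c(\varphi)$ to $c(\varphi t_a^{-1})$
\cite[Theorem 4.2]{OScontact}.
\item[(O4)] The knot Floer homology of the binding in $-Y(\varphi)$ is supported
in Alexander gradings $[-g,g]$ and has rank one in grading $-g$. The class
$c(\varphi)$ is the image in $\HFh(-Y(\varphi))$ of the generator in this
grading. It is multiplicative under connected sum.
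\end{enumerate}

For bordered manifolds $X$ and $X'$ with the same boundary, let $\Mor(X,X')$
denote the homology of the complex of morphisms from
$\widehat{\mathit{CFD}}(X)$ to $\widehat{\mathit{CFD}}(X')$.
Lipshitz--Ozsv\'ath--Thurston \cite{LOT} identify it with $\HFh(-X\cup X')$.

\begin{theorem}[{\cite[Theorem 1.1]{Cohen}}]\label{CohenTheorem}
Under these identifications, composition
\[
\Mor(X_1,X_2)\otimes\Mor(X_2,X_3)\to\Mor(X_1,X_3)
\]
is the map induced by the pair of pants cobordism from
$(-X_1\cup X_2)\sqcup(-X_2\cup X_3)$ to $-X_1\cup X_3$.
\end{theorem}

The next statement is \cite[Theorem 1.1]{ZemkeDuality}, summed over $\Spinc$
structures. Here $\Phi$ is the mod $2$ Ozsv\'ath--Szab\'o invariant of a closed
$4$-manifold.

\begin{theorem}[Zemke]\label{TraceTheorem}
Let $X$ be a closed connected oriented $4$-manifold with $b^+(X)>1$. Let
$Y\subset X$ be a closed connected nonseparating $3$-manifold, and let $W$ be the
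cobordism from $Y$ to itself obtained by cutting $X$ along $Y$. Let
$\Sigma\subset Y$ be a closed oriented surface of genus $G\geq2$ whose two copies
in $W$ are homologous. Then
\begin{equation}\label{TraceFormula}
\tr\bigl(F^+_W\colon\HF^+(Y|\Sigma)\to\HF^+(Y|\Sigma)\bigr)
=\sum_{\langle c_1(\mathfrak t),[\Sigma]\rangle=2G-2}\Phi_{X,\mathfrak t}(1).
\end{equation}
\end{theorem}

The right-hand side of \eqref{TraceFormula} does not involve $Y$. We denote it by
$\Phi(X|\Sigma)$.

\section{Concordances as morphisms}

A cobordism between bordered manifolds will always be a product along the
boundary. Maps on $\HFh$ are defined using the path traced out there by the
basepoint.

\begin{lemma}\label{Action}
A cobordism $W$ from $E$ to $E'$ determines a class $f\in\Mor(E,E')$ such that,
for every bordered manifold $T$, the cobordism $(-T\times I)\cup W$ induces the
map $m\mapsto f\circ m$ on $\Mor(T,E)$. Likewise, a cobordism $\mathcal U$ from
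$-T$ to $-T'$ determines a class $\theta\in\Mor(T',T)$ such that, for every $E$,
the cobordism $\mathcal U\cup(E\times I)$ induces $m\mapsto m\circ\theta$.
\end{lemma}

\begin{proof}
After rounding corners, $\partial W=-E\cup E'$. Let $f$ be the image of the
generator of $\HFh(S^3)$ under the map induced by $W$ with a ball removed.
Filling the end $-E\cup E'$ of the pair of pants for $(T,E,E')$ with $W$ produces
$(-T\times I)\cup W$. The first claim now follows from Theorem
\ref{CohenTheorem} and the composition law for graph cobordisms
\cite{ZemkeHat}. For the second, fill the end $-T'\cup T$ of the pair of pants
for $(T',T,E)$ with $\mathcal U$.
\end{proof}

Let $P$ be a torus with one boundary component. The open book $(P,\mathrm{id})$
describes the Stein fillable contact structure on $N=\#^2S^1\times S^2$. Write
$K_P$ for its binding and $c_N$ for its contact class, which is nonzero and has
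nonzero image in $\HF^+$.

Let $K\subset S^3$ be a nontrivial fibered knot with open book $(F,\varphi)$.
Then $Y_n(K)=Y(\varphi^n)$, and the binding is the lift $K_n$ of $K$. Let $E_n(K)$
be the exterior of $K_n$ in $-Y_n(K)$, bordered by its meridian and longitude.
Page-framed surgery on $K_n\#K_P$ in $-(Y_n(K)\#N)$ gives the surface bundle
\[
M_n(K)=E_n(K)\cup(P\times S^1),
\]
whose fiber $\Sigma=F\cup P$ has genus at least $2$. Thus there are bordered
manifolds $T_0\cong P\times S^1$ and $T_\infty\cong(S^1\times D^2)\#N$, not
depending on $K$ or $n$, with
\[
-T_0\cup E_n(K)=M_n(K),\qquad -T_\infty\cup E_n(K)=-(Y_n(K)\#N).
\]
The knot $K_n\#K_P$ lies in $T_\infty$. So the two-handle cobordism between these
two manifolds is $\mathcal U\cup(E_n(K)\times I)$, for a fixed cobordism
$\mathcal U$ from $-T_0$ to $-T_\infty$. If $\theta$ is the class which Lemma
\ref{Action} assigns to $\mathcal U$, then (O2) and (O4) say that
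\begin{equation}\label{ContactAsComposite}
\widehat c\circ\theta=c_n(K)\otimes c_N.
\end{equation}

Now let $A$ be a concordance between nontrivial tight fibered knots $K$ and $K'$.
They have the same genus, since $\tau$ is a concordance invariant. Let $W_n(A)$
be the exterior of the lifted annulus in $Z_n(A)$, and put
\[
Q_n(A)=(-T_0\times I)\cup W_n(A).
\]
This is a cobordism from $M_n(K)$ to $M_n(K')$, and it is an $n$-fold cyclic cover
of $Q_1(A)$. Choose Seifert hypersurface $H_A\subset W_1(A)$ whose boundary is the
connected surface formed by $F$, $F'$ and an annulus. Discarding closed
components, we may take $H_A$ to be connected. The union of $H_A$ with
$P\times I$ is a homology between the fibers $\Sigma$ and $\Sigma'$, and it lifts
to every $Q_n(A)$. By (O1), we may therefore make the following definition.

\begin{definition}
Let $\lambda_n(A)\in\F$ be the scalar by which $Q_n(A)$ maps
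$\HF^+(M_n(K)|\Sigma)$ to $\HF^+(M_n(K')|\Sigma')$.
\end{definition}

\begin{proposition}\label{Transfer}
We have $\lambda_1(A)=1$. If $\lambda_n(A)=1$, then
$\Fh_{Z_n(A)}(c_n(K))=c_n(K')$.
\end{proposition}

\begin{proof}
Let $f$ be the class which Lemma \ref{Action} assigns to $W_n(A)$. The class
$f\circ\widehat c=\Fh_{Q_n(A)}(\widehat c)$ lies in $\HFh(M_n(K')|\Sigma')$ and is
$\Z/2$-homogeneous. Its image in $\HF^+$ is $\lambda_n(A)$ times the generator.
The cobordism $(-T_\infty\times I)\cup W_n(A)$ is the sum of $Z_n(A)$ and
$N\times I$ along an arc, so it induces $\Fh_{Z_n(A)}\otimes\mathrm{id}$.
Associativity of composition and \eqref{ContactAsComposite} give
\begin{equation}\label{Associativity}
(f\circ\widehat c)\circ\theta=f\circ(\widehat c\circ\theta)
=\Fh_{Z_n(A)}(c_n(K))\otimes c_N.
\end{equation}

If $n=1$, then $Z_n(A)=S^3\times I$, and $c_1(K)$ generates $\HFh(S^3)$ because
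$K$ is tight. So the right-hand side of \eqref{Associativity} has nonzero image in
$\HF^+$. Cobordism maps commute with $\HFh\to\HF^+$, so $f\circ\widehat c$ has
nonzero image too. Hence $\lambda_1(A)=1$.

If $\lambda_n(A)=1$, then $f\circ\widehat c$ is the distinguished generator for
$M_n(K')$. By \eqref{ContactAsComposite}, the left-hand side of
\eqref{Associativity} is then $c_n(K')\otimes c_N$. As $c_N\neq0$, the second
claim follows.
\end{proof}

\section{Composition and traces}

\begin{proposition}\label{Frobenius}
If $n$ is a power of $2$, then $\lambda_n(A)=1$.
\end{proposition}

\begin{proof}
Let $A'$ be the concordance from $K'$ to $K$ obtained by running $A$ backward.
Glue $Q_n(A)$ to $Q_n(A')$ along both ends to form a closed $4$-manifold $X_n$.
It contains $P\times S^1\times S^1$. If $a,b\subset P$ are curves meeting once,
their products with the two circle factors are four tori spanning two hyperbolic
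summands of the intersection form. Hence $b^+(X_n)\geq2$.

First cut $X_n$ along $M_n(K)$. Theorem \ref{TraceTheorem} and the composition law
give
\begin{equation}\label{FirstCut}
\Phi(X_n|\Sigma)=\lambda_n(A')\lambda_n(A).
\end{equation}

For the second cut, observe that $H_A$, $H_{A'}$ and $P\times S^1$ fit together
into a closed connected nonseparating hypersurface $H\subset X_1$, which meets
$M_1(K)$ in $\Sigma$. The covering $X_n\to X_1$ is the cyclic one dual to $H$.
Let $W$ be $X_1$ cut along $H$. The two copies of $\Sigma$ in $W$ are homologous,
because they cobound $M_1(K)$ cut along $\Sigma$. Thus $F^+_W$ restricts to an
endomorphism $\alpha$ of the finite-dimensional space $\HF^+(H|\Sigma)$. Cutting
$X_n$ along one lift of $H$ leaves $n$ copies of $W$ placed end to end. By the
composition law, this cobordism induces $\alpha^n$. So Theorem \ref{TraceTheorem}
gives
\begin{equation}\label{SecondCut}
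\Phi(X_n|\Sigma)=\tr(\alpha^n).
\end{equation}

Every matrix $\beta$ over $\F_2$ satisfies $\tr(\beta^2)=\tr(\beta)^2=\tr(\beta)$.
So for $n$ a power of $2$, equations \eqref{FirstCut} and \eqref{SecondCut} give
\[
\lambda_n(A')\lambda_n(A)=\tr(\alpha^n)=\tr(\alpha)=\lambda_1(A')\lambda_1(A).
\]
The last product is $1$ by Proposition \ref{Transfer}, applied to $A$ and to $A'$.
\end{proof}

Theorem \ref{ContactTheorem} follows from Propositions \ref{Transfer} and
\ref{Frobenius}.

\section{Chains of Floer classes}

In this section every closed $3$-manifold carrying a knot is a $\Z/2$-homology
sphere, and every knot is null-homologous. Changing a path of basepoints alters a
map on $\HFh$ only by terms which involve the action of $H_1(-;\F)$
\cite{ZemkeHat}. So for $\Z/2$-homology spheres and $\Z/2$-homology cobordisms,
neither the groups $\HFh$ nor the maps between them depend on basepoints or
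paths.

\subsection{Relations}
Let $R=\F[U,V]/(UV)$, with $U$ and $V$ in Alexander gradings $-1$ and $1$. Let
$C=C(Y,K)$ be the knot Floer complex over $R$, summed over $\Spinc$ structures.
Its part $C_s$ in Alexander grading $s$ is the complex usually called
$\widehat A_s$. Put $B=\HFh(Y)$. Setting $(U,V)$ equal to $(0,1)$ and to $(1,0)$
gives maps
\[
v,h\colon H_*(C_s)\to B.
\]
They satisfy $hU=h$, $vU=0$, $vV=v$ and $hV=0$. The map $v$ preserves the Maslov
grading $\gr_w$, the map $h$ preserves $\gr_z$, and $\gr_w-\gr_z=2s$ on $C_s$.

Zemke's link cobordism maps specialize, under each of these two substitutions, to
the graph cobordism maps of the ambient $4$-manifold
\cite{ZemkeLink,ZemkeGradings}. We use this in two cases.
\begin{enumerate}
\item[(Z1)] A concordance in a $\Z/2$-homology cobordism $Z$ induces a chain map
on $C$ which preserves the Alexander grading. Both $v$ and $h$ intertwine it with
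$\Fh_Z$.
\item[(Z2)] The pair of pants cobordism for a connected sum induces a graded
homotopy equivalence
$C(Y_1,K_1)\otimes_RC(Y_2,K_2)\simeq C(Y_1\#Y_2,K_1\#K_2)$ \cite{ZemkeSums}. Under
it and the K\"unneth isomorphism for $\HFh$, we have $v=v\otimes v$ and
$h=h\otimes h$.
\end{enumerate}

\begin{definition}
For $s\in\Z$, let
\begin{align*}
\rho_s&=\{(h(a),v(a)):a\in H_*(C_s)\}\subset B\oplus B,\\
\rho_s^\perp&=\{(\beta,\beta'):\beta\circ h=\beta'\circ v\text{ on }H_*(C_s)\}
\subset B^*\oplus B^*.
\end{align*}
\end{definition}

\begin{lemma}\label{Relations}
\begin{enumerate}
\item If $(b,b')\in\rho_s$ and $s'<s$, then $(b,0)\in\rho_{s'}$.
\item If $(b_j,b_j')\in\rho_{s_j}(K_j)$ for $j=1,2$, then
$(b_1\otimes b_2,\,b_1'\otimes b_2')\in\rho_{s_1+s_2}(K_1\#K_2)$.
\item Statement \textup{(2)} also holds with $\rho^\perp$ in place of $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply a representing cycle by $U^{s-s'}$. For (2), take the tensor
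product of representing cycles and apply (Z2).

For (3), let $C^\vee=\Hom_R(C,R)$. Its two specializations have homology $B^*$, so
$\rho_s(C^\vee)\subset B^*\oplus B^*$ is defined. We claim that
\begin{equation}\label{Duality}
\rho_{-s}(C^\vee)=\rho_s^\perp.
\end{equation}
Let $R^*$ be the graded $\F$-dual of $R$. There is an exact sequence of graded
$R$-modules
\[
0\to R\to\F[U^{\pm1}]\oplus\F[V^{\pm1}]\to R^*\to0,
\]
in which a pair $y$ is sent to the functional that takes $x\in R$ to the sum of
the two constant terms of $xy$. Apply $\Hom_R(C,-)$, which is exact because $C$ is
free, and take the part in Alexander grading $-s$. We have
$\Hom_R(C,R^*)_{-s}=\Hom_\F(C_s,\F)$, so we obtain an exact sequence
\[
H_*(C^\vee_{-s})\xrightarrow{(h,v)}B^*\oplus B^*\longrightarrow H_*(C_s)^*,
\]
whose second map is $(\beta,\beta')\mapsto\beta\circ h+\beta'\circ v$. This proves
\eqref{Duality}. Since $(C_1\otimes_RC_2)^\vee=C_1^\vee\otimes_RC_2^\vee$,
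statement (3) follows by applying the proof of (2) to the dual complexes.
\end{proof}

\subsection{Killing the contact class}
Let $\varphi$ be an open book of genus $g\geq1$ with connected binding $K$. From
now on, $C$, $B$ and $\rho_s$ refer to the knot $K\subset-Y(\varphi)$, and
$c=c(\varphi)\in B$.

\begin{definition}
A sequence of integers $e=(e_1,e_2,\dots)$ \emph{kills} $K$ if there are
$b_0,b_1,\ldots\in B$, almost all zero, such that $b_0=c$ and
$(b_{i-1},b_i)\in\rho_{e_i-g}$ for every $i\geq1$.
\end{definition}

We order sequences lexicographically and add them termwise.

\begin{lemma}\label{Killing}
\begin{enumerate}
\item If $e$ kills $K$ and $e'\leq e$, then $e'$ kills $K$.
\item If $e$ kills $K$ and $e'$ kills $K'$, then $e+e'$ kills $K\#K'$.
\item If $e$ does not kill $K$ and $e'$ does not kill $K'$, then $e+e'$ does not
kill $K\#K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
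For (1), let $i$ be the first index with $e_i'<e_i$. Keep $b_0,\dots,b_{i-1}$,
replace all later terms by zero, and apply Lemma \ref{Relations}(1). Statement (2)
follows from Lemma \ref{Relations}(2) and (O4).

For (3), consider the map
\[
\bigoplus_{i\geq1}H_*(C_{e_i-g})\to\bigoplus_{i\geq0}B
\]
which sends the $i$th summand to positions $i-1$ and $i$ by $h$ and $v$,
respectively. The sequence $e$ kills $K$ exactly when $(c,0,0,\dots)$ lies in its
image. So $e$ fails to kill $K$ exactly when there are
$\beta_0,\beta_1,\ldots\in B^*$ with $\beta_0(c)=1$ and
$(\beta_{i-1},\beta_i)\in\rho^\perp_{e_i-g}$ for every $i\geq1$. By Lemma
\ref{Relations}(3), the termwise tensor product of such sequences for $K$ and $K'$
is such a sequence for $K\#K'$.
\end{proof}

For $u\geq1$, define $e^u$ by $e^u_i=\lceil i/u\rceil$. Thus $e^u$ lists each
positive integer $u$ times, in increasing order.

\begin{proposition}\label{Surgery}
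The sequence $e^u$ kills $K$ if and only if $c(\varphi t_\partial^{-u})=0$.
\end{proposition}

\begin{proof}
Write $Y'=Y(\varphi t_\partial^{-u})$, so that $-Y'$ is $-1/u$ surgery on
$K\subset-Y(\varphi)$. By the rational surgery formula \cite{OSrational},
$\HFh(-Y')$ is the homology of the mapping cone of
\[
\bigoplus_{t\in\Z}C_{\lfloor t/u\rfloor}\longrightarrow\bigoplus_{t\in\Z}B_t.
\]
Here each $B_t$ is a copy of $B$, and the summand with index $t$ maps to $B_t$ by
$v$ and to $B_{t-1}$ by $h$. Let $\iota_t\colon B\to\HFh(-Y')$ be induced by the
inclusion of $B_t$. Let $t_0$ be the largest $t$ with $\lfloor t/u\rfloor=-g$, so
that
\[
\lfloor(t_0+i)/u\rfloor=e^u_i-g\qquad(i\geq1).
\]
We may assume that $\partial C\subset(U,V)C$. By (O4), the generators of $C$ then
lie in Alexander gradings $[-g,g]$, and exactly one of them, $x$, lies in grading
$-g$. It follows that, for $s\leq-g$, the map $h\colon H_*(C_s)\to B$ is an
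isomorphism and the image of $v$ is contained in $\F c$.

\emph{Step 1: $e^u$ kills $K$ if and only if $\iota_{t_0}(c)=0$.} The latter holds
exactly when there are classes $a_t\in H_*(C_{\lfloor t/u\rfloor})$, almost all
zero, for which $v(a_t)+h(a_{t+1})$ is $c$ when $t=t_0$ and is zero otherwise.
Suppose that the least $t$ with $a_t\neq0$ is at most $t_0$. Then $h(a_t)=0$,
although $h$ is injective in this range. So $a_t=0$ for all $t\leq t_0$, and the
remaining equations say exactly that $e^u$ kills $K$.

\emph{Step 2: $\iota_t(c)=0$ for $t\neq t_0$.} We may assume $c\neq0$. If $t>t_0$,
put $s=\lfloor t/u\rfloor>-g$. Since $\partial x\in UC$, the element $V^{s+g}x$ is
a cycle. It is sent to $c$ by $v$ and to $0$ by $h$, so $\iota_t(c)=0$. If
$t<t_0$, put $s=\lfloor(t+1)/u\rfloor\leq-g$, and let $a\in H_*(C_s)$ be the
homogeneous class with $h(a)=c$. The Maslov grading of $v(a)$ differs from that of
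$c$ by $2s\neq0$. Since $v(a)\in\F c$, we have $v(a)=0$, and again
$\iota_t(c)=0$.

\emph{Step 3: $\iota_{t_0}(c)=c(\varphi t_\partial^{-u})$.} Let $D_u$ be the
cobordism from $-Y(\varphi)$ to $-Y'$ obtained by attaching $(-1)$-framed
two-handles along $u$ page-parallel copies of $K$. Apply (O3) $u$ times to the
open book $(F\natural P,\varphi\natural\mathrm{id})$, in which $\partial F$ is not
boundary-parallel, and cancel the factor $c_N$. This gives
\begin{equation}\label{Naturality}
\sum_{\mathfrak s}\Fh_{D_u,\mathfrak s}(c)=c(\varphi t_\partial^{-u}).
\end{equation}

After handle slides, $D_u$ is a composite of two cobordisms. The first attaches a
linear chain of $u-1$ unknots with framing $-2$, and creates a lens space summand
$L$. Each of its $\Spinc$ structures either induces zero or tensors with one of
the $u$ generators of $\HFh(L)$, and every generator occurs \cite{OSplumbed}. The
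second is the single two-handle cobordism used in the proof of the rational
surgery formula. Its $\Spinc$ structures induce the inclusions $\iota_t$; see
\cite[Theorem 1.1]{OSinteger}, \cite[Sections 6--7]{OSrational} and \cite{MT}.
Consequently the nonzero terms in \eqref{Naturality} take exactly the nonzero
values among the $\iota_t(c)$. By Step 2, every nonzero term equals
$\iota_{t_0}(c)$, and there is such a term if $\iota_{t_0}(c)\neq0$.

It remains to see that at most one term is nonzero. When $u=1$, the $\Spinc$
structures extending that of $c$ correspond bijectively to the indices $t$, so
this follows from Step 2. In that case the remaining term is
$c(\varphi t_\partial^{-1})$, by \eqref{Naturality}. In general $D_u$ is a
composite of $u$ cobordisms of this kind, glued along rational homology spheres,
so the claim follows by induction from the composition law.

Steps 1 and 3 together prove the proposition.
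\end{proof}

\section{The main theorem}

\begin{theorem}[Theorem \ref{MainTheorem}]
Let $K$ and $K'$ be nontrivial tight fibered knots which are smoothly concordant.
Then $r(K)=r(K')$, $\mu(K)=\mu(K')$, and $\omega(K)=\omega(K')$.
\end{theorem}

\begin{proof}
Let $A$ be a concordance from $K$ to $K'$, and write the prime decompositions as
$K=J_1\#\cdots\#J_r$ and $K'=J_1'\#\cdots\#J'_{r'}$. The summands of a fibered knot
are fibered. They are tight because $\tau$ and $g$ are additive and $\tau\leq g$.
By Lemma \ref{Types}, all of them have positive coefficient.

Let $n$ be a large power of $2$. The $n$-fold branched covers of all these knots
are $\Z/2$-homology spheres, and $Z_n(A)$ is a $\Z/2$-homology cobordism
\cite{CG}. Since $K$ and $K'$ have the same genus, (Z1) and Theorem
\ref{ContactTheorem} show that
\begin{equation}\label{Invariance}
\text{every sequence which kills $K_n$ also kills $K'_n$.}
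\end{equation}

Set
\[
u_i=\lfloor n\omega(J_i)\rfloor+1,\qquad u_j'=\lfloor n\omega(J_j')\rfloor-3,
\]
and take $n$ large enough that every $u_j'\geq1$. Let $\varphi_i$ and $\varphi_j'$
be the monodromies of $J_i$ and $J_j'$. By (F1),
\[
\omega(\varphi_i^nt_\partial^{-u_i})<0\qquad\text{and}\qquad
\omega\bigl((\varphi_j')^nt_\partial^{-u_j'}\bigr)\geq3.
\]
These open books describe rational homology spheres. So Lemma \ref{Thresholds} and
Proposition \ref{Surgery} show that $e^{u_i}$ kills $(J_i)_n$, and that $e^{u_j'}$
does not kill $(J_j')_n$. The lift of a connected sum is the connected sum of the
lifts. By Lemma \ref{Killing}(2) and (3),
\[
e=\sum_{i=1}^re^{u_i}\ \text{ kills }K_n,\qquad
e'=\sum_{j=1}^{r'}e^{u_j'}\ \text{ does not kill }K_n'.
\]
By \eqref{Invariance}, $e$ kills $K'_n$. Hence $e'>e$, by Lemma \ref{Killing}(1).

The first entries of $e$ and $e'$ are $r$ and $r'$, so $r'\geq r$. Exchanging $K$
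and $K'$ gives $r=r'$. Now $e$ begins with exactly $\min_iu_i$ entries equal to
$r$, followed by a larger entry, and $e'$ begins with exactly $\min_ju'_j$ entries
equal to $r$. So $e'>e$ forces $\min_ju_j'\leq\min_iu_i$, that is,
\[
\lfloor n\mu(K')\rfloor-3\leq\lfloor n\mu(K)\rfloor+1.
\]
Dividing by $n$ and letting $n\to\infty$ gives $\mu(K')\leq\mu(K)$. Equality
follows by symmetry.

Finally, if $r=1$, then $\omega=\mu$ for both knots. If $r>1$, then $\omega=0$ for
both, by Lemma \ref{Types}.
\end{proof}

\section{Application: cases of Baker's conjecture}

\begin{proof}[Proof of Corollary \ref{Independence}]
Suppose that there is a nontrivial relation among the members of the family.
Moving the negative terms to the other side gives concordant knots $K$ and $K'$,
each a connected sum of members of the family, with no summand in common. Both are
tight fibered knots. They have the same genus, so both are nontrivial. By Theorem
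\ref{MainTheorem}, $\mu(K)=\mu(K')$. Thus a summand of $K$ and a summand of $K'$
have the same coefficient, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Simple}]
The knots in question are the positive torus knots $T_{p,q}$ with
$(p-2)(q-2)\leq3$. Fix one, and let $g$ be its genus. For any $(p',q')$-cable of a
knot $J$ with $p'\geq2$ and $q'\geq1$, the genus $g'$ of the cable satisfies
$2g'=2p'g(J)+(p'-1)(q'-1)$. Equivalently,
\begin{equation}\label{Genus}
4g'+2-p'q'=(p'-2)(q'-2)+4p'g(J).
\end{equation}
Applied to $T_{p,q}$, this gives $4g+2-pq\leq3$, so $pq>4g-2$.

Let $K$ be a tight fibered knot concordant to $T_{p,q}$. It has genus $g$. By
Theorem \ref{MainTheorem}, it is prime and
\[
\omega(K)=\frac1{pq}<\frac1{4g-2}.
\]
By Lemma \ref{Types}, $K$ is the $(p',q')$-cable of a knot $J$, with $p'q'=pq$. So
the left-hand side of \eqref{Genus} is at most $3$. If $J$ were nontrivial, the
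right-hand side would be at least $4p'-(p'-2)>3$. Hence $J$ is trivial and
$K=T_{p',q'}$. Since $K$ and $T_{p,q}$ have the same genus and $p'q'=pq$, we get
$p'+q'=p+q$. Therefore $K=T_{p,q}$.
\end{proof}

\end{document}
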